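\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}

\def\la{\lambda}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\Ga{\Gamma}
\def\phi{\varphi}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\X{\mathcal X}
\def\Hom{\operatorname{Hom}}
\def\supp{\operatorname{supp}}
\def\Sh{\operatorname{Sh}}

\begin{document}
\title{Rapid decay, uniformly in the generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a torsion-free hyperbolic group. I prove that the subgroups of $G$ generated by $s$ elements all satisfy one and the same rapid decay inequality, with respect to those generators, however long the generators are. On a ball of radius $k$ the best constant lies between $(1+k/s)^{s/2}$ and $C^sk^3(1+k/s)^{s/2}$, where $C$ depends only on $G$.

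This determines, up to a constant factor, the uniform rate of convergence in the formulae for the spectral radius, the asymptotic entropy and the growth rate. It also shows that two of these groups having the same relations up to length $R$ have operator norms that agree to within $O((\log R/R)^2)$, which is best possible apart from the logarithm. Finally, the entropies of the images in $G$ of a fixed random walk form a well-ordered set, whose closure is the set of its entropies on limit groups.
\end{abstract}

\maketitle

\section{Introduction}\label{S-intro}

For a group $\Ga$ and a finitely supported function $f:\Ga\to\C$, let $\la_\Ga(f)$ be the operator of left convolution by $f$ on $\ell^2(\Ga)$. Its norm is at least $\|f\|_2$. Haagerup \cite{Haa} discovered that in a free group it is not much more: if $f$ is supported on words of length at most $k$, then $\|\la_\Ga(f)\|\le(k+1)^{3/2}\|f\|_2$. An inequality of this kind, with any polynomial in $k$, is known as {\it rapid decay}. Jolissaint \cite{Jo} and de la Harpe \cite{Har} established it for hyperbolic groups.

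Rapid decay passes to the subgroup generated by any elements $g_1,\dots,g_s$, with length now measured in the $g_i$. However, the constant obtained in this way grows with the lengths of the $g_i$. It therefore says nothing about a sequence of tuples going to infinity, which is the situation in the theory of limit groups. The purpose of this paper is to remove the dependence on the tuple.

Let $F_s$ be the free group on $x_1,\dots,x_s$. A {\it marked group} is a quotient $\Ga$ of $F_s$. Write $B_k(\Ga)$ for the image in $\Ga$ of the words of length at most $k$. Two marked groups {\it agree to length} $R$ if the same words of length at most $R$ are trivial in both. This makes the marked groups into a compact metrisable space.

Throughout, $G$ is a nontrivial torsion-free hyperbolic group, and $C$ denotes a constant depending only on $G$, not necessarily the same at each occurrence. Let $\X_s(G)$ be the closure of the set
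\[
\{F_s/\ker\phi\,:\,\phi\in\Hom(F_s,G)\}.
\]
So $\X_s(G)$ consists of the subgroups of $G$ with $s$ chosen generators, together with their limits, the {\it limit groups over} $G$. Define $M(s,k)$ to be the least number such that
\begin{equation}\label{E-RD}
\|\la_\Ga(f)\|\le M(s,k)\,\|f\|_2
\end{equation}
for all $\Ga\in\X_s(G)$ and all $f$ supported on $B_k(\Ga)$. The trivial bound $M(s,k)\le(2s+1)^{k/2}$ is exponential in $k$. The main result replaces it by a polynomial.

\begin{theorem}\label{T-1}
For all $s,k\ge1$ we have
\[
(1+k/s)^{s/2}\le M(s,k)\le C^sk^3(1+k/s)^{s/2}.
\]
\end{theorem}

The lower bound comes from $\Z^s$, which lies in $\X_s(G)$. Thus, up to the factor $C^sk^3$, no tuple behaves worse than a commuting one.

The closest earlier results concern convergence of norms. Louder and Magee \cite{LM} constructed, for each limit group over a free group, particular homomorphisms to free groups that are injective on $B_k$ and have polynomial distortion. From Haagerup's inequality they deduced that operator norms converge along these homomorphisms. Ozawa \cite{Oz} has recently shown that norms converge along {\it every} convergent sequence of marked subgroups, provided that the ambient group is what he calls uniformly exact. As a consequence, the spectral radius formula converges uniformly over probability measures with support of a given size. He proves uniform exactness for a class containing the free groups and their limit groups, and conjectures it for torsion-free hyperbolic groups.

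I do not prove uniform exactness here. The problem treated is that of the {\it rate} of such uniform convergence, and Theorem \ref{T-1} settles this, up to a constant factor, for every torsion-free hyperbolic group. As far as I know, Theorem \ref{T-1} and the rates below are new even when $G$ is free.

For $\Ga\in\X_s(G)$ and a probability measure $\mu$ on $B_1(\Ga)$, the logarithmic growth rate, the asymptotic entropy and (for symmetric $\mu$) the spectral radius are
\[
\omega=\lim_{k\to\infty}\frac{\log|B_k(\Ga)|}{k},\qquad
h=\lim_{k\to\infty}\frac{H(\mu^{*k})}{k},\qquad
\rho=\lim_{k\to\infty}\mu^{*2k}(1)^{1/2k}=\|\la_\Ga(\mu)\|.
\]
Here $H$ is the Shannon entropy.

\begin{theorem}\label{T-2}
Let $k\ge s$. For all such $\Ga$ and $\mu$, each of the three numbers
\[
\log|B_k(\Ga)|-k\omega,\qquad H(\mu^{*k})-kh,\qquad \log\frac{\rho^{2k}}{\mu^{*2k}(1)}
\]
lies between $0$ and $Cs\log(2k/s)$, where $\mu$ is assumed symmetric for the third. For a suitable $s$-tuple in $G$ and a suitable symmetric $\mu$, all three are at least $\frac16s\log(2k/s)$.
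\end{theorem}

In particular, the number of steps needed to find any of $\omega$, $h$ and $\log\rho$ to a given accuracy is linear in $s$. It depends neither on the generators nor on their weights.

The next result compares two groups.

\begin{theorem}\label{T-3}
Let $f\in\C[F_s]$ be supported on words of length at most $r$, where $r\ge1$. Suppose that $\Ga,\Ga'\in\X_s(G)$ agree to length $R\ge4r$, and that $\|\la_\Ga(f)\|\le\|\la_{\Ga'}(f)\|$. Then
\[
\|\la_{\Ga'}(f)\|-\|\la_\Ga(f)\|\le C\Big(\frac{sr\log R}{R}\Big)^2\,\|\la_{\Ga'}(f)\|.
\]
\end{theorem}

An example in Section \ref{S-proof3} shows that the difference can be as large as a constant multiple of $R^{-2}$.

Fujiwara and Sela \cite{FS} proved that the growth rates of the subgroups of a hyperbolic group form a well-ordered set. Their main step is to show, using actions on real trees, that growth rates converge to the growth rate of the limit group. Theorem \ref{T-2} supplies a rate for this convergence. It also supplies the corresponding step for entropy, with the following consequence.

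\begin{theorem}\label{T-4}
Fix a probability measure $\mu$ on $\{1,x_1^{\pm1},\dots,x_s^{\pm1}\}$, and let $h(\Ga)$ be the asymptotic entropy of its image in $\Ga$. Then
\[
\mathcal H(\mu):=\{h(F_s/\ker\phi)\,:\,\phi\in\Hom(F_s,G)\}
\]
is a well-ordered subset of $\R$, and its closure is $\{h(\Ga):\Ga\in\X_s(G)\}$. In particular, $0$ is an isolated point of $\mathcal H(\mu)$.
\end{theorem}

The usual proof of rapid decay cuts a geodesic triangle at its centre, and pays for the number of places where a side might be cut; see Chatterji and Ruane \cite{CR}. In our situation that number is not under control. In Section \ref{S-tri} we pay instead for the logarithm of the size of the supports, and for the number of their points in a coset of a cyclic subgroup. That periodic words are the essential obstruction is familiar from the product theorems of Razborov \cite{Ra}, Safin \cite{Sa}, and Delzant and Steenbock \cite{DS}. The logarithms come from always following the smaller of two branches, as in the heavy path decomposition of Sleator and Tarjan \cite{ST}. The points of a ball in a cyclic coset are then counted with the quasimorphisms of Calegari and Fujiwara \cite{CF}.

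\section{Preliminaries}\label{S-prelims}

Fix a word metric $d$ on $G$. Put $|x|=d(1,x)$, and
\[
(x|y)_w=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big),\qquad (x|y)=(x|y)_1.
\]
For each $x$ choose a geodesic from $1$ to $x$, and let $x[t]$ be its vertex at distance $t$ from $1$. The following facts are standard \cite[Chapters III.H and III.$\Ga$]{BH}. There is an integer $\de\ge1$ such that:
\begin{itemize}
\item[(H1)] $(x|z)\ge\min\{(x|y),(y|z)\}-\de$ for all $x,y,z\in G$;
\item[(H2)] on any geodesics from $w$ to $x$ and from $w$ to $y$, the two points at distance $t\le(x|y)_w$ from $w$ are at most $\de$ apart.
\end{itemize}
Also, since $G$ is torsion-free:
\begin{itemize}
\item[(H3)] every element other than $1$ lies in a unique maximal cyclic subgroup, and this subgroup is its centraliser.
\end{itemize}

We need two further results from the literature.

\begin{proposition}[{Calegari and Fujiwara \cite[Theorem A$'$]{CF}}]\label{P-CF}
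There is a constant $\Delta=\Delta(G)$ such that for every $a\ne1$ in $G$ there is a function $\psi:G\to\R$ with
\[
\psi(a)=1,\qquad \psi(x^n)=n\psi(x),\qquad|\psi(xy)-\psi(x)-\psi(y)|\le\Delta
\]
for all $x,y\in G$ and $n\in\Z$.
\end{proposition}

Their theorem assumes that no positive power of $a$ is conjugate to its inverse. This holds here by (H3).

\begin{proposition}[{Sela \cite{Se}; see also Reinfeldt and Weidmann \cite{RW}}]\label{P-Noeth}
Every subset $W$ of $F_s$ has a finite subset $W_0$ such that any homomorphism $F_s\to G$ that is trivial on $W_0$ is trivial on $W$.
\end{proposition}

A {\it cyclic coset} will mean a coset of a cyclic subgroup of $G$. Left and right cosets give the same family of sets.

\begin{lemma}\label{L-count}
Let $\phi\in\Hom(F_s,G)$, and let $B_k$ be the image of the words of length at most $k$, where $k\ge1$. Then every cyclic coset contains at most $C^sk(1+k/s)^s$ elements of $B_k$.
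\end{lemma}

\begin{proof}
After translating by the inverse of one of these elements, it is enough to count the powers of an element $a\ne1$ that lie in $B_{2k}$. Take $\psi$ from Proposition \ref{P-CF}. Suppose that $a^m=\phi(w)$, where $w$ has length at most $2k$ and exponent sum $n_i$ in $x_i$. Then
\[
\Big|m-\sum_{i=1}^sn_i\,\psi(\phi(x_i))\Big|\le2k\Delta.
\]
So each vector $(n_1,\dots,n_s)$ allows at most $4k\Delta+1$ values of $m$. As $\sum|n_i|\le2k$, the number of vectors is at most $2^s\binom{2k+s}{s}\le(2e)^s(1+2k/s)^s$.
\end{proof}

The next lemma is well known; the commutator argument is that of Paulin \cite{Pa}.

\begin{lemma}\label{L-slide}
Let $m$ be the number of elements of $G$ of length at most $8\de$. Suppose that $r\ge1$ and $d(x,y)\ge10mr$. Then the elements of $G$ that move both $x$ and $y$ by at most $r$ lie in a single cyclic subgroup.
\end{lemma}

\begin{proof}
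Put $L=d(x,y)$ and $r_1=mr$, and let $c$ be a geodesic from $x$ to $y$. Suppose that $\ga$ moves $x$ and $y$ by at most $r_1$. Let $c'$ be a geodesic from $x$ to $\ga y$. Its length is $L+\tau$, where $\tau=\tau(\ga)$ is an integer with $|\tau|\le r_1$. Both $(x|\ga x)_{\ga y}$ and $(y|\ga y)_x$ are at least $L-r_1$. Applying (H2) to compare $\ga c(t)$ with $c'(t+\tau)$, and then $c'(t+\tau)$ with $c(t+\tau)$, we get
\begin{equation}\label{E-slide}
d\big(\ga c(t),c(t+\tau)\big)\le2\de\qquad(2r_1\le t\le L-2r_1).
\end{equation}

Now let $\ga\ne1$ and $\ga'$ move $x$ and $y$ by at most $r$. Then \eqref{E-slide} applies to $\ga'$, and to $\ga^j$ for $0\le j\le m$. Its range includes every $t$ within $2r_1$ of $\lfloor L/2\rfloor$. In the commutator $\ga^j\ga'\ga^{-j}\ga'^{-1}$ the four shifts cancel, so this commutator moves $c(\lfloor L/2\rfloor)$ by at most $8\de$. Only $m$ elements of $G$ do so. Hence two of these $m+1$ commutators are equal, and $\ga'$ commutes with a nontrivial power of $\ga$. By (H3), $\ga'$ lies in the maximal cyclic subgroup containing $\ga$.
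\end{proof}

We use it for elements that share a beginning and an end which overlap.

\begin{cor}\label{C-overlap}
There is a constant $B=B(G)\ge1$ with the following property. Let $Y\subseteq G$, and let $p,q,D$ be real numbers with $D\ge1$. Suppose that for all $a,a'\in Y$
\[
(a|a')\ge p,\qquad(a^{-1}|a'^{-1})\ge q,\qquad\big||a|-|a'|\big|\le D,\qquad p+q-|a|\ge BD.
\]
Then $Y$ lies in a cyclic coset.
\end{cor}

\begin{proof}
Take $B=10m(1+2\de)+3$. Fix $a\in Y$, and note that $p,q\le|a|$. Put $t_1=\lceil|a|-q\rceil$ and $t_2=\lfloor p-D\rfloor$. Then $0\le t_1\le t_2\le|a|$ and $t_2-t_1\ge10m(D+2\de)$.

For $a'\in Y$ put $\ga=a'a^{-1}$ and $\tau=|a'|-|a|$. Then $\ga$ carries the geodesic from $1$ to $a$ to a geodesic from $\ga$ to $a'$, and $(1|\ga)_{a'}=(a'^{-1}|a^{-1})\ge q$. Let $t$ be $t_1$ or $t_2$. Since $|a|-t\le q$, (H2) shows that $\ga\,a[t]$ is within $\de$ of $a'[t+\tau]$. Since $t+\tau\le p$, this last point is within $\de$ of $a[t+\tau]$. So $\ga$ moves $a[t_1]$ and $a[t_2]$ by at most $D+2\de$, and Lemma \ref{L-slide} applies.
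\end{proof}

From now on, $N$ is a positive integer, $\ell=\log(2N)$ and $K=\de+1$.

\begin{lemma}\label{L-light}
Let $X\subseteq G$ have at most $N$ elements. One can assign to each $x\in X$ a set $\Lambda(x)\subseteq[0,|x|]$ of at most $C\ell$ numbers, in such a way that $(x|y)\in\Lambda(x)\cup\Lambda(y)$ for all $x,y\in X$.
\end{lemma}

\begin{proof}
Let $X_x(t)=\{z\in X:(x|z)\ge t\}$, and define
\[
\Lambda(x)=\big\{t\in\tfrac12\Z\cap[0,|x|]\,:\,|X_x(t-\de)|\ge2|X_x(t+2\de)|\big\}.
\]
Suppose that $t_1<\dots<t_n$ lie in $\Lambda(x)$ and are at least $3\de$ apart. Then $|X_x(t_1-\de)|\ge2^{n-1}|X_x(t_n-\de)|$, and the last set contains $x$. So $n\le1+\log_2N$, which gives $|\Lambda(x)|\le C\ell$.

Now let $t=(x|y)$. By (H1), the sets $X_x(t+2\de)$ and $X_y(t+2\de)$ are disjoint, and each is contained in both $X_x(t-\de)$ and $X_y(t-\de)$. If the first is no larger than the second then $t\in\Lambda(x)$. Otherwise $t\in\Lambda(y)$.
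\end{proof}

Say that $u'$ {\it continues} $u$ if
\[
(u|u')\ge|u|-K-\de\qquad\text{and}\qquad|u'|\ge|u|+K+2\de.
\]
Call $U\subseteq G$ {\it unbranched} if, whenever $u',u''\in U$ both continue some $u\in U$, we have
\[
(u'|u'')\ge\min\{|u'|,|u''|\}-K-3\de.
\]

\begin{lemma}\label{L-unbranched}
A set $U\subseteq G$ with at most $N$ elements can be partitioned into at most $1+\log_2N$ unbranched sets.
\end{lemma}

\begin{proof}
For $u\in U$ let $\Sh(u)=\{x\in U:(x|u)\ge|u|-K-2\de\}$, a set containing $u$. Partition $U$ according to the value of $\lfloor\log_2|\Sh(u)|\rfloor$. If $u'$ continues $u$ and $x\in\Sh(u')$, then $(x|u')\ge|u|$, and so $x\in\Sh(u)$ by (H1).

Suppose then that $u,u',u''$ are in the same part, and that $u'$ and $u''$ continue $u$. The sets $\Sh(u')$ and $\Sh(u'')$ each fill more than half of $\Sh(u)$. So they have a common point $x$, and (H1) applied to $u',x,u''$ gives the required inequality.
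\end{proof}

\section{Counting triangles with sides in a finite set}\label{S-tri}

Call a pair $(u,v)\in G^2$ {\it reduced} if $|u|+|v|\le|uv|+2K$. For such a pair, with $a=uv$, we have
\begin{equation}\label{E-red}
(u|a)\ge|u|-K,\qquad(v^{-1}|a^{-1})\ge|v|-K.
\end{equation}
For functions $\al,\be$ on $G$, define
\[
(\al\circ\be)(a)=\sum_{\substack{uv=a\\(u,v)\text{ reduced}}}\al(u)\be(v).
\]
In this section all functions are nonnegative, $\|\cdot\|$ is the $\ell^2$ norm, and $\kappa\ge1$.

\begin{proposition}\label{P-red}
Suppose that the supports $U$ and $V$ of $\al$ and $\be$ each have at most $N$ elements, and that $A\subseteq G$ has at most $\kappa$ elements in any cyclic coset. Then
\[
\big\|1_A\cdot(\al\circ\be)\big\|\le C\kappa^{1/2}\ell^{3/2}\,\|\al\|\,\|\be\|.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{L-unbranched} to $U$ and to $V^{-1}$, and write $\al=\sum\al_j$ and $\be=\sum\be_j$ accordingly. Then $\sum\|\al_j\|\le C\ell^{1/2}\|\al\|$, and likewise for $\be$. So we can assume that $U$ and $V^{-1}$ are unbranched, provided that we prove the stronger bound
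\begin{equation}\label{E-goal}
\sum_{a\in A}(\al\circ\be)(a)^2\le C\kappa\ell\,\|\al\|^2\|\be\|^2.
\end{equation}

Let $Q$ be the set of quadruples $(u,v,u',v')\in U\times V\times U\times V$ such that $(u,v)$ and $(u',v')$ are reduced, $uv=u'v'\in A$, and $t:=|u'|-|u|\ge0$. The left side of \eqref{E-goal} is at most
\begin{equation}\label{E-Q}
2\sum_Q\al(u)\be(v)\al(u')\be(v').
\end{equation}
For a quadruple in $Q$, the definition of a reduced pair gives $|v|-|v'|\ge t-2K$. By \eqref{E-red} and (H1),
\begin{equation}\label{E-cont}
(u|u')\ge|u|-K-\de,\qquad(v^{-1}|v'^{-1})\ge\min\{|v|,|v'|\}-K-\de.
\end{equation}
Since $u^{-1}u'=vv'^{-1}$, it follows that
\begin{equation}\label{E-dist}
t\le d(u,u')=d(v^{-1},v'^{-1})\le t+2K+2\de.
\end{equation}

With $B$ as in Corollary \ref{C-overlap}, put
\[
\eta=\frac1{4B},\qquad T_0=8K+20\de+4KB,\qquad T_i=(1+\eta)^iT_0.
\]
Among the quadruples with $t<T_0$, each of the pairs $(u,v)$ and $(u',v')$ determines the other up to $C$ choices, by \eqref{E-dist}. By the Cauchy--Schwarz inequality, these quadruples contribute at most $C\|\al\|^2\|\be\|^2$ to \eqref{E-Q}. Divide the rest into the sets $Q_i$, $i\ge0$, defined by $T_i\le t<T_{i+1}$.

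\

{\bf Step 1: at most $\kappa$ quadruples in $Q_i$ have a given pair $(u',v)$.} Write $T=T_i$ and $D=\eta T+2K$. The choice of $\eta$ and $T_0$ ensures that
\begin{equation}\label{E-T}
(1-\eta)T-4K-10\de\ge BD.
\end{equation}
Such a quadruple is determined by its product $a=uv=u'v'$. Let $Y\subseteq A$ be the set of these products. For $a\in Y$ we have
\[
|u'|+|v|-t-2K\le|a|\le|u'|+|v|-t,
\]
so the lengths of elements of $Y$ differ by at most $D$. By \eqref{E-red} and (H1), the first two hypotheses of Corollary \ref{C-overlap} hold with $p=|u'|-K-\de$ and $q=|v|-K-\de$. Also $p+q-|a|\ge T-2K-2\de\ge BD$ by \eqref{E-T}. Hence $Y$ lies in a cyclic coset, and $|Y|\le\kappa$.

\

{\bf Step 2: at most $\kappa$ quadruples in $Q_i$ have a given pair $(u,v')$.} Again the quadruple is determined by its product $a$. This time
\[
|u|+|v'|+t-2K\le|a|\le|u|+|v'|+t,
\]
so again the lengths differ by at most $D$. Take two such quadruples $(u,v,u',v')$ and $(u,\tilde v,\tilde u',v')$, with products $a$ and $\tilde a$. By \eqref{E-cont}, both $u'$ and $\tilde u'$ continue $u$. As $U$ is unbranched, $(u'|\tilde u')\ge|u|+T-K-3\de$. Then \eqref{E-red} and two applications of (H1) give
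\[
(a|\tilde a)\ge p:=|u|+T-K-5\de.
\]
In the same way, $v^{-1}$ and $\tilde v^{-1}$ have length at least $|v'|+T-2K$, and continue $v'^{-1}$. As $V^{-1}$ is unbranched,
\[
(a^{-1}|\tilde a^{-1})\ge q:=|v'|+T-3K-5\de.
\]
Now $p+q-|a|\ge(1-\eta)T-4K-10\de$. So \eqref{E-T} and Corollary \ref{C-overlap} again show that there are at most $\kappa$ products.

\

{\bf Step 3: the sum over $i$.} From Steps 1 and 2 and the Cauchy--Schwarz inequality, any four functions $f_1,\dots,f_4$ satisfy
\begin{equation}\label{E-four}
\sum_{Q_i}\big(f_1(u')f_2(v)\big)\big(f_3(u)f_4(v')\big)\le\kappa\,\|f_1\|\,\|f_2\|\,\|f_3\|\,\|f_4\|.
\end{equation}
There may be many nonempty sets $Q_i$, so one more observation is needed.

For $u\in U$ let $n_u(r)$ be the number of points of $U$ within distance $r$ of $u$. Call $i$ {\it critical} for $u$ if $n_u(3T_i)\ge2n_u(T_i/3)$. Since $n_u$ is nondecreasing and $1\le n_u\le N$, at most $C\ell$ indices are critical for a given $u$. So, if $\al^{(i)}$ is the restriction of $\al$ to the points for which $i$ is critical, then
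\[
\sum_i\|\al^{(i)}\|^2\le C\ell\,\|\al\|^2.
\]
Define critical indices for $v\in V$, and the functions $\be^{(i)}$, in the same way, using the distance $d(v^{-1},v'^{-1})$ on $V$. They satisfy the corresponding bound.

For a quadruple in $Q_i$, \eqref{E-dist} gives $T_i\le d(u,u')\le2T_i$. The balls of radius $T_i/3$ about $u$ and $u'$ are therefore disjoint, and both lie in the ball of radius $3T_i$ about either point. Hence $i$ is critical for at least one of $u$ and $u'$. For the same reason it is critical for at least one of $v$ and $v'$. Applying \eqref{E-four} to each of the four possibilities, we obtain
\[
\sum_i\sum_{Q_i}\al(u)\be(v)\al(u')\be(v')
\le4\kappa\,\|\al\|\,\|\be\|\sum_i\|\al^{(i)}\|\,\|\be^{(i)}\|
\le C\kappa\ell\,\|\al\|^2\|\be\|^2.
\]
This proves \eqref{E-goal}.
\end{proof}

We can now allow cancellation.

\begin{proposition}\label{P-tri}
Suppose that the support of each of $f_1,f_2,f_3$ has at most $N$ elements, and has at most $\kappa$ elements in any cyclic coset. Then
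\[
\sum_{abc=1}f_1(a)f_2(b)f_3(c)\le C\kappa^{1/2}\ell^{5/2}\,\|f_1\|\,\|f_2\|\,\|f_3\|.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{L-light} to the union $X$ of the three supports and their inverses, which has at most $6N$ elements. For $x\in X$ put
\[
\Lambda^*(x)=\Lambda(x)\cup\{|x|-t:t\in\Lambda(x^{-1})\},
\]
a subset of $[0,|x|]$ with at most $C\ell$ elements. For a triple $(a,b,c)$ contributing to the sum, put
\[
t_1=(a|c^{-1}),\qquad t_2=(b|a^{-1}),\qquad t_3=(c|b^{-1}).
\]
Then $t_1+t_2=|a|$, $t_2+t_3=|b|$ and $t_3+t_1=|c|$. Consider the three conditions
\[
t_1\in\Lambda^*(a),\qquad t_2\in\Lambda^*(b),\qquad t_3\in\Lambda^*(c).
\]
Since $t_1\in\Lambda(a)\cup\Lambda(c^{-1})$, either the first or the third holds. By cyclic symmetry, at least one of any two holds, and so at least two of the three hold. By cyclic symmetry again, it is enough to bound the sum $\Sigma$ over the triples that satisfy the second and third conditions.

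Let $\mathcal B$ be the set of pairs $(b_1,b_2)$ such that $b=b_1b_2\in\supp f_2$ and $b_1=b[\lfloor t\rfloor]$ for some $t\in\Lambda^*(b)$. Let $\mathcal C$ be the set of pairs $(c_1,c_2)$ such that $c=c_1c_2\in\supp f_3$ and $c_1=c[\lceil t\rceil]$ for some $t\in\Lambda^*(c)$. Each $b$, and each $c$, gives at most $C\ell$ pairs.

For a triple counted in $\Sigma$, take the pairs given by $t_2$ and $t_3$. Then $b_2^{-1}$ and $c_1$ are at distance $\lceil t_3\rceil$ from $1$, on geodesics to $b^{-1}$ and to $c$ respectively. By (H2), the element $w=b_2c_1$ has length at most $\de+2$. Put
\[
z=b_2,\qquad u=c_2^{-1}w^{-1},\qquad v=b_1^{-1}.
\]
Then $a=uv$, $b=v^{-1}z$ and $c=z^{-1}u^{-1}$. The pair $(u,v)$ is reduced, because
\[
|u|+|v|\le t_1+\de+2+t_2\le|a|+2K.
\]

Define $\be_z(v)=f_2(v^{-1}z)$ if $(v^{-1},z)\in\mathcal B$, and $\al_{z,w}(u)=f_3(z^{-1}u^{-1})$ if $(z^{-1}w,w^{-1}u^{-1})\in\mathcal C$, both functions being $0$ otherwise. Each has at most $N$ points in its support, and for each $w$
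\[
\sum_z\|\be_z\|^2\le C\ell\,\|f_2\|^2,\qquad\sum_z\|\al_{z,w}\|^2\le C\ell\,\|f_3\|^2.
\]
Hence Proposition \ref{P-red}, with $A=\supp f_1$, gives
\begin{align*}
\Sigma&\le\sum_{|w|\le\de+2}\ \sum_z\sum_af_1(a)\,(\al_{z,w}\circ\be_z)(a)\\
&\le C\kappa^{1/2}\ell^{3/2}\|f_1\|\sum_{|w|\le\de+2}\ \sum_z\|\al_{z,w}\|\,\|\be_z\|
\le C\kappa^{1/2}\ell^{5/2}\|f_1\|\,\|f_2\|\,\|f_3\|.\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorem \ref{T-1}}\label{S-proof1}

\begin{proof}
We first show that for $\Ga\in\X_s(G)$, and $f,g$ both supported on $B_k(\Ga)$,
\begin{equation}\label{E-bil}
\|f*g\|_2\le b(k)\,\|f\|_2\|g\|_2,\qquad\text{where }b(k)=C^sk^3(1+k/s)^{s/2}.
\end{equation}
This statement involves only the relations of $\Ga$ of length at most $4k$. So we can assume that $\Ga=\phi(F_s)\subseteq G$. We can also assume that $f,g\ge0$. Apply Proposition \ref{P-tri} to $f$, $g$ and $c\mapsto(f*g)(c^{-1})$, all of which are supported on $B_{2k}(\Ga)$. The sum there is $\|f*g\|_2^2$. We can take $N=(2s+1)^{2k}$, so that $\ell\le C^sk$. By Lemma \ref{L-count} we can take $\kappa=C^sk(1+k/s)^s$. This gives \eqref{E-bil}.

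Next we pass to the operator norm. Put $g_0=f^**f$ and $g_{j+1}=g_j*g_j$, so that $g_j$ is supported on $B_{2^{j+1}k}(\Ga)$. Since the canonical trace on the group von Neumann algebra is faithful,
\[
\|\la_\Ga(f)\|=\lim_{j\to\infty}\|g_j\|_2^{2^{-j-1}}.
\]
By \eqref{E-bil} and induction,
\[
\|g_j\|_2^{2^{-j-1}}\le\|f\|_2\prod_{i=0}^jb(2^ik)^{2^{-i-1}}.
\]
Now $b(2^ik)\le2^{i(s/2+3)}b(k)$, and $\sum_{i\ge0}2^{-i-1}=\sum_{i\ge0}i2^{-i-1}=1$. So $M(s,k)\le2^{s/2+3}b(k)$, which is the upper bound.

For the lower bound, take $a\ne1$ in $G$, and define
\begin{equation}\label{E-cyc}
\phi(x_i)=a^{(2k+1)^{i-1}}\qquad(1\le i\le s).
\end{equation}
The resulting map from $\Z^s$ to $\Ga=\langle a\rangle$ is injective on $B_k(\Z^s)$. Hence
\begin{equation}\label{E-ball}
|B_k(\Ga)|\ge\binom{k+s}{s}\ge(1+k/s)^s.
\end{equation}
As $\Ga$ is abelian, the indicator function $f$ of this ball has $\|\la_\Ga(f)\|=|B_k(\Ga)|=|B_k(\Ga)|^{1/2}\|f\|_2$.
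\end{proof}

\section{Proof of Theorem \ref{T-2}}\label{S-proof2}

\begin{proof}
The first two numbers are nonnegative by subadditivity. The third is nonnegative because $\mu^{*2k}(1)=\|\mu^{*k}\|_2^2\le\rho^{2k}$. Write $M=M(s,k)$. For $k\ge s$ we have $\log k\le s+\log(k/s)$, so Theorem \ref{T-1} gives $\log M\le Cs\log(2k/s)$. It is therefore enough to bound each number by $2\log M$.

\

{\bf Growth.} Write $B_k=B_k(\Ga)$. For a finite set $Y\subseteq\Ga$, the Cauchy--Schwarz inequality and \eqref{E-RD} give
\[
|B_k|\,|Y|=\|1_{B_k}*1_Y\|_1\le|B_kY|^{1/2}M\,|B_k|^{1/2}|Y|^{1/2}.
\]
So $|B_kY|\ge M^{-2}|B_k|\,|Y|$, and hence $|B_{nk}|\ge(M^{-2}|B_k|)^n$. Letting $n\to\infty$, we get $k\omega\ge\log|B_k|-2\log M$.

\

{\bf Entropy.} Put $\nu=\mu^{*k}$, and let $\xi$ be any finitely supported probability measure on $\Ga$. By \eqref{E-RD} and Jensen's inequality,
\begin{align*}
M\ge\big\langle\sqrt\nu*\sqrt\xi,\sqrt{\nu*\xi}\,\big\rangle
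&=\sum_{\nu(x)\xi(y)>0}\nu(x)\xi(y)\Big(\frac{(\nu*\xi)(xy)}{\nu(x)\xi(y)}\Big)^{1/2}\\
&\ge\exp\Big(\tfrac12\big(H(\nu)+H(\xi)-H(\nu*\xi)\big)\Big).
\end{align*}
Taking $\xi=\nu^{*(n-1)}$ and using induction, we get $H(\nu^{*n})\ge n(H(\nu)-2\log M)$. Hence $kh\ge H(\mu^{*k})-2\log M$.

\

{\bf Spectral radius.} For symmetric $\mu$ we have
\[
\rho^{2k}=\|\la_\Ga(\mu^{*k})\|^2\le M^2\|\mu^{*k}\|_2^2=M^2\mu^{*2k}(1).
\]

\

For the last assertion take the tuple \eqref{E-cyc}. Let $\mu$ be the image of the measure on $\Z^s$ that has mass $1/2$ at the origin and $1/(4s)$ at each of its neighbours. Since $\Ga\cong\Z$, we have $\omega=h=0$ and $\rho=1$. The measure $\mu^{*k}$ can be computed in $\Z^s$. There the Fourier transform of one step satisfies
\[
0\le1-\frac1s\sum_{i=1}^s\sin^2(\theta_i/2)\le\exp\Big(-\frac1{\pi^2s}\sum_{i=1}^s\theta_i^2\Big)\qquad(|\theta_i|\le\pi).
\]
On integrating the $k$th power, we find that $\max\mu^{*k}\le(\pi s/(4k))^{s/2}$. So both $H(\mu^{*k})$ and $-\log\mu^{*2k}(1)$ are at least
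\[
\frac s2\log\frac{4k}{\pi s}\ge\frac s6\log\frac{2k}s.
\]
By \eqref{E-ball}, $\log|B_k(\Ga)|$ is also at least $\frac s6\log(2k/s)$.
\end{proof}

\section{Proof of Theorem \ref{T-3}}\label{S-proof3}

The passage from a polynomial bound to convergence of norms is that of Louder and Magee \cite{LM}, with Chebyshev polynomials in place of powers.

\begin{proof}
Put $\sigma=\|\la_\Ga(f)\|$ and $\sigma'=\|\la_{\Ga'}(f)\|$. Two words of length at most $R/2$ have the same image in $\Ga$ exactly when they have the same image in $\Ga'$. So an element of $\C[F_s]$ supported on such words has the same $\ell^2$ norm in the two groups. In particular, if $\sigma=0$ then $\sigma'=0$. We can therefore assume that $\sigma>0$, and write $\sigma'=\sigma\cosh\theta$ with $\theta\ge0$.

Let $n=\lfloor R/(4r)\rfloor\ge R/(8r)$, let $P_n$ be the Chebyshev polynomial defined by $P_n(\cos y)=\cos ny$, and put
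\[
g=P_n\big(2\sigma^{-2}f^*f-1\big)\in\C[F_s].
\]
This is supported on words of length at most $2rn\le R/2$. By the spectral theorem, $\|\la_\Ga(g)\|\le1$, while $\|\la_{\Ga'}(g)\|\ge P_n(\cosh2\theta)=\cosh2n\theta$. Hence
\[
\cosh2n\theta\le M(s,2rn)\,\|g\|_{\ell^2(\Ga')}=M(s,2rn)\,\|g\|_{\ell^2(\Ga)}\le M(s,2rn).
\]
By Theorem \ref{T-1}, the logarithm of the right side is at most $Cs\log R$. So $\theta\le Csr\log R/R$. The result follows, since $1-\sigma/\sigma'=1-1/\cosh\theta\le\theta^2/2$.
\end{proof}

{\bf Example.\quad} Let $\Ga'=\langle a\rangle\subseteq G$ be marked by the pair $(a,a^R)$. It agrees to length $R$ with $\Ga=\Z^2$, which therefore lies in $\X_2(G)$. For $f=1+x_1-x_2$ we have
\[
\|\la_\Ga(f)\|=3,\qquad\|\la_{\Ga'}(f)\|=\max_{|z|=1}|1+z-z^R|.
\]
For $|z|=1$ we have $9-|1+z-z^R|^2\ge|1-z|^2+|1+z^R|^2$, and also $R|1-z|+|1+z^R|\ge2$. So the squares of the two norms differ by at least $4/(R^2+1)$. Thus the exponent $2$ in Theorem \ref{T-3} cannot be increased, for any $G$.

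\section{Proof of Theorem \ref{T-4}}\label{S-proof4}

\begin{proof}
The entropy of the image of $\mu^{*k}$ in $\Ga$ depends only on the relations of length at most $2k$. So, by Theorem \ref{T-2}, $h$ is a uniform limit of locally constant functions on $\X_s(G)$, and is continuous. The space $\X_s(G)$ is compact, and the groups $F_s/\ker\phi$ are dense in it. Hence $h(\X_s(G))$ is the closure of $\mathcal H(\mu)$.

For the well-ordering we argue as in \cite{FS}. Suppose that $\Ga_n=F_s/\ker\phi_n$ and that $h(\Ga_n)$ is strictly decreasing. On passing to a subsequence, we can assume that $\Ga_n$ converges to some $\Ga=F_s/W$. By continuity, $h(\Ga_n)>h(\Ga)$ for all $n$.

Take $W_0\subseteq W$ from Proposition \ref{P-Noeth}. For large $n$ the homomorphism $\phi_n$ is trivial on $W_0$, and hence on $W$. So $\Ga_n$ is a quotient of $\Ga$. As entropy cannot increase under a map, $h(\Ga_n)\le h(\Ga)$, a contradiction.

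Finally, the trivial homomorphism shows that $0\in\mathcal H(\mu)$. It is isolated because a well-ordered set contains no sequence decreasing to $0$.
\end{proof}

\section{Questions and conjectures}\label{S-Q}

\begin{enumerate}
\item[1.] Does Theorem \ref{T-1} hold, with some polynomial, for all hyperbolic groups with torsion? The difficulty is in Lemma \ref{L-count}, since a homogeneous quasimorphism vanishes on any element that is conjugate to its inverse.

\item[2.] Can the factor $(\log R)^2$ be removed from Theorem \ref{T-3}?
\end{enumerate}

For fixed $s$, Theorem \ref{T-1} places the exponent of $k$ between $s/2$ and $s/2+3$. I expect that the only extremal examples are the free abelian groups and the free groups.

\begin{conj}
For fixed $G$ and $s$ we have $M(s,k)=O\big(k^{\max(s,3)/2}\big)$ as $k\to\infty$.
\end{conj}

\end{document}
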